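\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\vfi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mm}{\mathcal{M}^-_{\lambda, \Lambda}}
\newcommand{\Mp}{\mathcal{M}^+_{\lambda, \Lambda}}
\newcommand{\aom}{\alpha_\omega}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\parindent=0pt
\parskip=3pt

\title[Optimal regularity for Isaacs equations in the plane]{Optimal regularity for Isaacs equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the optimal interior regularity for the uniformly elliptic Isaacs equations $\inf_a\sup_b \tr(A_{ab}D^2u)=0$ in two dimensions. If $\omega$ is the ratio of the ellipticity constants, solutions are of class $C^{2,\alpha}$ with $1+\alpha=\arctan\sqrt{3\omega}\,/\arctan\sqrt{\omega/3}$, and an explicit solution attains this exponent. It decays like $\omega^{-1/2}$, while the previously known exponents decay like $\omega^{-1}$. All smaller exponents are obtained for a large class of nonhomogeneous operators.
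\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the best H\"older exponent for the second derivatives of viscosity solutions of
\begin{equation}\label{eq}
F(D^2u)=0
\end{equation}
in planar domains, with no convexity assumption on $F$.

Let ${\mathcal S}_2$ be the space of symmetric $2\times2$ matrices, with the operator norm. Given $\Lambda>\lambda>0$, Pucci's operators $\Mp(M)$ and $\Mm(M)$ are the maximum and the minimum of $\tr(AM)$ over $\lambda I\le A\le\Lambda I$. We always assume that
\begin{equation}\label{ell}
\Mm(M-N)\le F(M)-F(N)\le\Mp(M-N)\qquad\hbox{for all }M,N\in{\mathcal S}_2\,,
\end{equation}
and we set
$$
\omega=\frac\Lambda\lambda\,,\qquad k=\frac{\omega-1}{\omega+1}\,.
$$
We call $F$ \emph{homogeneous} if $F(sM)=sF(M)$ for $s\ge0$. The main examples are the Isaacs operators of stochastic differential games,
$$
F(M)=\inf_a\sup_b\,\tr(A_{ab}M)\,,\qquad \lambda I\le A_{ab}\le\Lambda I\,.
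$$

In dimension five and higher, solutions of \eqref{eq} need not be $C^2$, see \cite{NTV}. In the plane, a classical theorem of Nirenberg \cite{N} states that they are $C^{2,\alpha}$ for some $\alpha>0$ depending only on $\omega$. Explicit exponents are usually derived from the linear equation with measurable coefficients satisfied by the first derivatives of $u$. The exponent $1/\omega$ goes back to Morrey \cite{M} and Talenti \cite{T}. It was improved by Baernstein and Kovalev \cite{BK} and by Hou and Zhu \cite{HZ}; see Goffi \cite{G} for the application of such linear estimates to \eqref{eq}. One can also regard \eqref{eq} as an autonomous Beltrami equation for the complex gradient of $u$. For that larger class of equations, Huang and Zhu \cite{HuZ} recently proved the sharp exponent $3/(2\omega+1)$, conjectured by Astala, Clop, Faraco, J\"a\"askel\"ainen and Koski \cite{ACFJK}. All these exponents are of order $1/\omega$ for large $\omega$. To our knowledge, neither the optimal exponent for planar Isaacs equations nor its order of magnitude was known.

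We prove in Theorem \ref{main} that, for homogeneous operators, the optimal exponent is
\begin{equation}\label{alpha}
\aom=\frac{\arctan\sqrt{3\omega}}{\arctan\sqrt{\omega/3}}-1\,.
\end{equation}
More precisely, every solution belongs to $C^{2,\aom}_{\rm loc}$ and is locally $C^{2,1}$ outside a discrete set. For each $\omega>1$, the median of three linear operators has a solution which is homogeneous of degree $2+\aom$, so the exponent cannot be increased. The number $\aom$ decreases from $1$ to $0$ as $\omega$ increases, and
$$
\aom\sim\frac{4}{\pi\sqrt{3\omega}}\qquad\hbox{as }\omega\to+\infty\,.
$$
For instance $\alpha_{100}\approx0.081$, to be compared with $3/201\approx0.015$.

In Theorem \ref{tame} we obtain every exponent below $\aom$ for nonhomogeneous operators whose difference quotients along lines have uniformly bounded variation. This covers semialgebraic operators and differences of convex Lipschitz functions. It yields Schauder estimates for Isaacs equations with finitely many controls and variable coefficients. For a completely arbitrary $F$ satisfying \eqref{ell}, our example shows that no exponent above $\aom$ is possible, but we do not prove the matching lower bound.

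Our starting point is the work of Leoni \cite{L}, who computed the homogeneous solutions of Pucci's equations in planar cones by integrating the angular equation explicitly; their existence for general operators is studied in \cite{ASS}. In \cite{L} the polar angle is written as a sum of two arctangents of an auxiliary parameter. One term can be read as the angle between $x$ and a principal axis of $D^2u(x)$, and the other as the rotation of that axis. We use these two angles as variables for an arbitrary homogeneous operator. The relation between degree and opening then becomes a control problem, which we solve exactly. To pass from homogeneous to general solutions we use a hodograph transformation, as Iwaniec and Manfredi \cite{IM} did for $p$--harmonic functions, and a blow--up argument in the manner of \cite{S}.

Section 2 contains the sharp bound on the degree of homogeneous solutions and the extremal example. In Section 3 we deduce a Liouville type theorem and the regularity results.

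\section{Homogeneous solutions}

We identify $\R^2$ with $\C$, and to $M\in{\mathcal S}_2$ we associate
$$
t=\frac{M_{11}+M_{22}}2\,,\qquad q=\frac{M_{11}-M_{22}}2-iM_{12}=|q|e^{i\vfi}\,.
$$
Then $M=tI+|q|S(\vfi)$, and its eigenvalues are $t\pm|q|$. Here and below
$$
S(\vfi)=\begin{pmatrix}\cos\vfi&-\sin\vfi\\-\sin\vfi&-\cos\vfi\end{pmatrix},\qquad
J=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
$$
One checks that $S^2=I$, $SS'=J$, $JS=-S'$ and $JS'=S$.

\begin{lemma}\label{graph}
There is a $k$--Lipschitz function ${\mathcal H}:\C\to\R$ such that $F(M)=0$ if and only if $t={\mathcal H}(q)$. If $F$ is homogeneous, then ${\mathcal H}(q)=|q|\,\tau(\vfi)$, where $\tau$ is Lipschitz, $2\pi$--periodic, and
\begin{equation}\label{tau}
\tau^2+\tau'^2\le k^2\quad\hbox{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
For fixed $q$, the function $F$ is an increasing bijection of $t\in\R$, and this defines ${\mathcal H}$. If $M$ is the difference of two zeros of $F$, then $\Mm(M)\le0\le\Mp(M)$, which means $|t|\le k|q|$. In the homogeneous case $|D{\mathcal H}|^2=\tau^2+\tau'^2$.
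\end{proof}

Let $F$ be homogeneous. Its zeros other than the origin are parametrized by
\begin{equation}\label{coord}
M=e^\rho\,\Gamma(\vfi)\,,\qquad \Gamma=\frac{\tau I+S}{\sqrt{1-\tau^2}}\,,\qquad \rho=\log|q|+\frac12\log(1-\tau^2)\,.
\end{equation}
The change of variables from $(\log|q|,\vfi)$ to $(\rho,\vfi)$ is bi--Lipschitz, with constants depending only on $\omega$. We introduce the symmetric matrix
$$
N(\vfi)=\frac{I+\tau S+\tau'S'}{1-\tau^2}\,,\qquad (1-k)\,I\le N\le\frac{1}{1-k}\,I\,.
$$

\begin{lemma}\label{hodo}
Let $x(\rho,\vfi)$ be a continuous $W^{1,2}_{\rm loc}$ map with values in the domain of a $C^2$ function $u$. If $D^2u(x(\rho,\vfi))=e^\rho\,\Gamma(\vfi)$, then
\begin{equation}\label{sys}
x_\vfi=JN(\vfi)\,x_\rho\quad\hbox{a.e.}
\end{equation}
\end{lemma}

\begin{proof}
The derivatives of $Du\circ x$ are $e^\rho\Gamma x_\rho$ and $e^\rho\Gamma x_\vfi$. Since $\Gamma$ is Lipschitz, the equality of the mixed distributional derivatives gives $\Gamma x_\vfi=\Gamma'x_\rho$. Moreover $\Gamma^{-1}=(S-\tau I)/\sqrt{1-\tau^2}$, so that
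$$
\Gamma^{-1}\Gamma'=\frac{J+\tau'S-\tau S'}{1-\tau^2}=JN\,.\qedhere
$$
\end{proof}

For $\sigma>0$, the map $x=e^{\sigma\rho}X(\vfi)$ solves \eqref{sys} exactly when
\begin{equation}\label{can}
X'=\sigma JNX\,.
\end{equation}
These maps describe the homogeneous solutions of \eqref{eq} in planar cones, of degree $\beta=2+1/\sigma$, through the formula $\beta(\beta-1)u=Mx\cdot x$. A nontrivial solution of \eqref{can} never vanishes, so we can write
$$
X=|X|(\cos\theta,\sin\theta)\,,\qquad \psi=2\theta+\vfi\,.
$$
Thus $\psi/2$ is the angle between $x$ and the eigenvector of $M$ with positive eigenvalue. For $e=X/|X|$ we have $\theta'=\sigma Ne\cdot e$, $Se\cdot e=\cos\psi$ and $S'e\cdot e=-\sin\psi$. Therefore
\begin{equation}\label{psi}
\psi'=1+2\sigma\,\frac{1+\tau\cos\psi-\tau'\sin\psi}{1-\tau^2}>1\,.
\end{equation}

We regard $\tau$ as a control subject to \eqref{tau}, and ask how long $\psi$ can take to go from $0$ to $\pi$. Write $\tau=k\sin\gamma$ with $|\gamma|\le\pi/2$. Then $\gamma$ is $1$--Lipschitz, being the limit as $\eps\downarrow0$ of the $1$--Lipschitz functions $\arcsin(\tau/(k+\eps))$.

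On the rectangle ${\mathcal R}=[-\pi/2,\pi/2]\times[0,\pi]$ of the $(\gamma,\psi)$--plane we define
\begin{gather*}
P=1-k\sin(\psi-\gamma)\,,\qquad Q=1-k^2\sin^2\gamma\,,\\
\Theta(\gamma,\psi)=\int_{\pi/2}^{\psi-\gamma}\frac{ds}{2(1-k\sin s)}-\sigma\int_0^\gamma\frac{ds}{1-k^2\sin^2s}\,,\\
\mu(\gamma,\psi)=\frac1{2P}+\frac\sigma Q+\frac{\sigma k\cos\gamma\sin\psi}{PQ}\,.
\end{gather*}
Equation \eqref{psi} reads
$$
\psi'=1+\frac{2\sigma}{Q}\big(P+(1-\gamma')\,k\cos\gamma\sin\psi\big)\,.
$$
Hence, along its solutions,
\begin{equation}\label{Theta}
\Theta'=\frac{\psi'-\gamma'}{2P}-\frac{\sigma\gamma'}{Q}=(1-\gamma')\,\mu\ge0\,.
\end{equation}
The function $\Theta$ is strictly increasing in $\psi$ and strictly decreasing in $\gamma$, and
\begin{equation}\label{sides}
\partial_\gamma\Theta=-\mu\quad\hbox{for }\psi\in\{0,\pi\}\,,\qquad \Theta(-\gamma,\pi-\psi)=-\Theta(\gamma,\psi)\,.
\end{equation}
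Since $\Theta(0,\pi)>0>\Theta(\pi/2,\pi)$, there is a unique $\bar\gamma=\bar\gamma(\sigma)\in(0,\pi/2)$ such that
$$
\Theta(\bar\gamma,\pi)=\Theta(-\bar\gamma,0)=0\,.
$$
If $(\gamma,\psi)\in{\mathcal R}$ and $\Theta(\gamma,\psi)\le0$, there is a unique $\gamma_0\in[-\bar\gamma,\gamma]$ with $\Theta(\gamma_0,0)=\Theta(\gamma,\psi)$. By \eqref{sides}, $\gamma_0$ is a $C^1$ function of $\Theta$, and
\begin{equation}\label{g0}
\frac{d\gamma_0}{d\Theta}=-\frac1{\mu(\gamma_0,0)}\,.
\end{equation}

\begin{lemma}\label{mu}
If $(\gamma,\psi)\in{\mathcal R}$ and $\Theta(\gamma,\psi)\le0$, then $\mu(\gamma,\psi)\ge\mu(\gamma_0,0)$.
\end{lemma}

\begin{proof}
The level curve of $\Theta$ issuing from $(\gamma_0,0)$ is a graph over $\gamma\ge\gamma_0$, with $d\psi/d\gamma=1+2\sigma P/Q$. In particular $\psi-\gamma\ge-\gamma_0$ on it.

Suppose first that $\gamma\ge|\gamma_0|$. Then $Q(\gamma)\le Q(\gamma_0)$. Moreover $-\gamma_0\le\psi-\gamma\le\pi+\gamma_0$, so that $\sin(\psi-\gamma)\ge\sin(-\gamma_0)$ and $P(\gamma,\psi)\le P(\gamma_0,0)$. The last term in $\mu$ is nonnegative and vanishes at $(\gamma_0,0)$, and the claim follows.

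It remains to consider $\gamma_0<0$ and $\gamma\in[\gamma_0,-\gamma_0]$. On this interval $\gamma\le\bar\gamma$, so $\Theta(\gamma,\pi)\ge0$ and the level curve stays in ${\mathcal R}$. Put $E=1+k\sin\gamma\cos\psi$. Then $E-P=k\cos\gamma\sin\psi$ and $\mu=\frac1{2P}+\frac{\sigma E}{PQ}$. Along the curve,
\begin{gather*}
\frac{dP}{d\gamma}=-\frac{2\sigma kP}{Q}\cos(\psi-\gamma)\,,\qquad \frac{dQ}{d\gamma}=-2k^2\sin\gamma\cos\gamma\,,\\
\frac{dE}{d\gamma}=k\cos(\psi+\gamma)-\frac{2\sigma kP}{Q}\sin\gamma\sin\psi\,.
\end{gather*}
Consequently,
\begin{align*}
\frac{d\mu}{d\gamma}&=\frac{2\sigma k}{PQ^2}\Big[\cos\gamma\,(Q\cos\psi+kE\sin\gamma)+\sigma\big(E\cos(\psi-\gamma)-P\sin\gamma\sin\psi\big)\Big]\\
&=\frac{2\sigma(1+\sigma)k\cos\gamma}{PQ^2}\,(k\sin\gamma+\cos\psi)\,.
\end{align*}
At a zero of $k\sin\gamma+\cos\psi$ we have $\sin\psi=\sqrt Q\ge\cos\gamma>0$. Since $d\psi/d\gamma>1$, the derivative of this factor is negative there. So the factor can only change sign from positive to negative, and the minimum of $\mu$ over $[\gamma_0,-\gamma_0]$ is attained at an endpoint. The endpoint $\gamma=-\gamma_0$ is covered by the first case.
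\end{proof}

\begin{lemma}\label{time}
Let $\tau$ satisfy \eqref{tau} and let $\psi$ solve \eqref{psi}. If $\psi(\vfi_1)=j\pi$ and $\psi(\vfi_2)=(j+1)\pi$ for some $j\in\Z$, then $\vfi_2-\vfi_1\le2\bar\gamma(\sigma)$.
\end{lemma}

\begin{proof}
Conditions \eqref{tau} and \eqref{psi} are invariant under $(\tau,\psi)\mapsto(-\tau,\psi\pm\pi)$, so we may take $j=0$. They are also invariant under the reversal
\begin{equation}\label{rev}
(\vfi,\gamma,\psi)\mapsto(-\vfi,-\gamma,\pi-\psi)\,,
\end{equation}
which changes the sign of $\Theta$.

By \eqref{Theta}, $\Theta$ is nondecreasing on $[\vfi_1,\vfi_2]$. As long as $\Theta\le0$, formulas \eqref{Theta}, \eqref{g0} and Lemma \ref{mu} give
$$
(\gamma-\gamma_0)'=\gamma'+(1-\gamma')\,\frac{\mu(\gamma,\psi)}{\mu(\gamma_0,0)}\ge1\quad\hbox{a.e.}
$$
Since $\gamma=\gamma_0$ at $\vfi_1$, we obtain
\begin{equation}\label{half}
\vfi-\vfi_1\le\gamma(\vfi)-\gamma_0(\vfi)\qquad\hbox{whenever }\Theta\le0\hbox{ at }\vfi\,.
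\end{equation}

If $\Theta$ vanishes at some $\vfi_*\in[\vfi_1,\vfi_2]$, then \eqref{half} gives $\vfi_*-\vfi_1\le\bar\gamma+\gamma(\vfi_*)$. By \eqref{rev}, also $\vfi_2-\vfi_*\le\bar\gamma-\gamma(\vfi_*)$, and we add the two inequalities.

Otherwise, by \eqref{rev}, we may assume $\Theta<0$ throughout. The final point then lies on the segment $\{\psi=\pi,\ \bar\gamma\le\gamma\le\pi/2\}$. Along this segment, \eqref{sides}, \eqref{g0} and Lemma \ref{mu} give
$$
\frac{d}{d\gamma}(\gamma-\gamma_0)=1-\frac{\mu(\gamma,\pi)}{\mu(\gamma_0,0)}\le0\,.
$$
As $\gamma-\gamma_0=2\bar\gamma$ at $\gamma=\bar\gamma$, the conclusion follows from \eqref{half}.
\end{proof}

The extremal operator is built from three linear ones. For $j=0,1,2$, let $e_j=(\cos\frac{j\pi}3,\sin\frac{j\pi}3)$ and
$$
L_j(M)=\Lambda\,Me_j\cdot e_j+\lambda\,M(Je_j)\cdot Je_j=(\Lambda+\lambda)\,t+(\Lambda-\lambda)\re\big(q\,e^{2\pi ij/3}\big)\,.
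$$
Their median
\begin{equation}\label{median}
F_*=\max_{i<j}\,\min\{L_i,L_j\}
\end{equation}
is an Isaacs operator satisfying \eqref{ell}. We will use the following equivalent form of \eqref{alpha}:
\begin{equation}\label{alpha2}
\aom\arctan\sqrt{\frac\omega3}=\arctan\frac{2\sqrt\omega}{\sqrt3\,(\omega+1)}\,.
\end{equation}
It shows in particular that $0<\aom<1$.

\begin{theorem}\label{homS}
{\rm(i)} Let $F$ be homogeneous, $\sigma>0$, and let $d\ge1$ be an integer. If \eqref{can} has a $2\pi d$--periodic solution which winds once counterclockwise around the origin in a period, then $1/\sigma\ge\aom$.

{\rm(ii)} Let $\beta=2+\aom$. In polar coordinates $(r,\theta)$, define $U$ by
$$
U=\im\,(x_1+i\sqrt\omega\,x_2)^\beta\quad\hbox{for }|\theta|\le\frac\pi6\,,\qquad U\Big(r,\theta+\frac\pi3\Big)=-U(r,\theta)\,.
$$
Then $U\in C^2(\R^2)$, $U$ is homogeneous of degree $2+\aom$, and $F_*(D^2U)=0$ in $\R^2$.
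\end{theorem}

\begin{proof}
(i) In one period, $\psi=2\theta+\vfi$ increases by $(2d+4)\pi$. Starting from a point where $\psi\in\pi\Z$, Lemma \ref{time} gives $2\pi d\le(2d+4)\,2\bar\gamma$. Hence $\bar\gamma\ge\pi/6$, that is, $\Theta(\pi/6,\pi)\ge0$. Computing the two integrals, we find
$$
\sqrt{1-k^2}\;\Theta\Big(\frac\pi6,\pi\Big)=\arctan\sqrt{\frac\omega3}-\sigma\arctan\frac{\sqrt{1-k^2}}{\sqrt3}\,.
$$
Since $\sqrt{1-k^2}=2\sqrt\omega/(\omega+1)$, the claim follows from \eqref{alpha2}.

(ii) Let $\zeta=x_1+i\sqrt\omega\,x_2$. For $\theta=\pi/6$,
$$
\arg\big(\zeta^{\beta-1}\zeta_\theta\big)=(\beta-1)\arctan\sqrt{\frac\omega3}+\pi-\arctan\sqrt{3\omega}=\pi\,,
$$
so that $U_\theta=0$ there. As $U$ is odd in $\theta$, its extension consists of even reflections across rays on which $U_\theta=0$. Together with $\beta>2$, this gives $U\in C^2(\R^2)$.

For $|\theta|\le\pi/6$ we have $L_0(D^2U)=0$, and $D^2U$ has
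$$
q=\beta(\beta-1)\Big(\frac{\omega+1}2\,\im\zeta^{\aom}-i\sqrt\omega\,\re\zeta^{\aom}\Big)\,.
$$
Since $|\arg\zeta|\le\arctan\sqrt{\omega/3}$, identity \eqref{alpha2} yields $3(\re q)^2\le(\im q)^2$. Therefore
$$
L_1(D^2U)\,L_2(D^2U)=\frac34(\Lambda-\lambda)^2\big(3(\re q)^2-(\im q)^2\big)\le0\,,
$$
and the median is zero. The operator $F_*$ is odd and invariant under the rotation by $\pi/3$, so the equation holds everywhere.
\end{proof}

\begin{remark}
{\rm The choice $\tau\equiv k$ corresponds to $F=\Mm$. Integrating \eqref{psi} from $\psi=0$ to the nodal ray $\cos\psi=-k$, one finds that $\theta=(\psi-\vfi)/2$ increases by
$$
\arctan\sqrt\omega+\frac{2-\beta}{\sqrt{(\beta-1+1/\omega)(\beta-1+\omega)}}\,\arctan\sqrt{\frac{\omega(\beta-1+1/\omega)}{\beta-1+\omega}}\,.
$$
This is the half--opening $g_\omega(\beta)$ computed in \cite[Theorem 2.4]{L}. The extremal operator $F_*$ corresponds instead to $\gamma'=\pm1$, with a switch each time $\psi$ crosses a multiple of $\pi$.}
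\end{remark}

\section{Applications to regularity}

We will use Nirenberg's theorem in the following form, see \cite{N}, \cite[Chapter 4]{FR} and \cite{G}. There are $\alpha_0\in(0,1)$ and $C$, depending only on $\omega$, such that if $F(0)=0$, then bounded viscosity solutions of \eqref{eq} in $B_1$ satisfy
\begin{equation}\label{nir}
\|u\|_{C^{2,\alpha_0}(B_{1/2})}\le C\,\|u\|_{L^\infty(B_1)}\,.
\end{equation}
In particular, viscosity solutions are classical.

A continuous planar map $g\in W^{1,2}_{\rm loc}$ is $K$--quasiregular if $|Dg|^2\le K\det Dg$ a.e., and quasiconformal if it is also injective. We need these standard facts, see \cite[Chapters 3 and 5]{AIM}.
\begin{itemize}
\item Compositions of quasiregular maps, and inverses of quasiconformal maps, are quasiregular. Isolated singularities of bounded quasiregular maps are removable.
\item A quasiregular map factors as $h\circ f$, with $f$ quasiconformal and $h$ holomorphic (Stoilow factorization). If it is defined in $\C$, then $f$ maps $\C$ onto $\C$, and $f$, $f^{-1}$ grow at most polynomially.
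\item A $K$--quasiregular map in $B_1$ satisfies
\begin{equation}\label{qr}
\sup_{B_{1/2}}|g|+\|Dg\|_{L^2(B_{1/2})}\le C(K)\,\|g\|_{L^2(B_1)}\,.
\end{equation}
\end{itemize}
Solutions of \eqref{sys} are quasiregular with a constant depending only on $\omega$, because $\det Dx=Nx_\rho\cdot x_\rho$.

Given a solution $u$, we denote by $q(x)$ and $t(x)$ the components of $D^2u(x)$. Thus $q=2u_{zz}$ and $t=2u_{z\bar z}$, where $z=x_1+ix_2$. By Lemma \ref{graph}, $|D^2u(x)-D^2u(y)|$ is comparable to $|q(x)-q(y)|$.

\subsection{Asymptotic behaviour and a Liouville type theorem}

\begin{lemma}\label{quasi}
If $u$ solves \eqref{eq}, then $q$ is quasiregular, with a constant depending only on $\omega$.
\end{lemma}

\begin{proof}
By Lemma \ref{graph}, $v=u(\cdot+h)-u$ satisfies $|v_{z\bar z}|\le k|v_{zz}|$, so $v_z$ is $\omega$--quasiregular. By \eqref{qr}, the $L^2$ norm of $D^2v$ is locally $O(|h|)$. Hence $q,t\in W^{1,2}_{\rm loc}$, and
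$$
|q_{\bar z}|=|t_z|=\frac12|Dt|\le\frac k2\,\big(|q_z|+|q_{\bar z}|\big)\quad\hbox{a.e.}
$$
This gives $|q_{\bar z}|\le\frac{k}{2-k}\,|q_z|$.
\end{proof}

We write $A\asymp B$ if $A/B$ lies between two positive constants.

\begin{theorem}\label{liou}
Let $F$ be homogeneous, and let $u$ be a solution of \eqref{eq} in a connected open set, with $D^2u$ not constant.

{\rm(i)} If $D^2u(x_0)=0$, then $|D^2u(x)|\asymp|x-x_0|^a$ near $x_0$, for some $a\ge\aom$.

{\rm(ii)} If $u$ is defined in $\R^2$ and $D^2u$ has polynomial growth, then $|D^2u(x)|\asymp|x|^a$ for large $|x|$, for some $a\ge\aom$.

In particular, a solution in $\R^2$ with $D^2u=o(|x|^{\aom})$ at infinity is a polynomial of degree at most two.
\end{theorem}

\begin{proof}
We take $x_0=0$ and factor $q=h\circ f$. In case (i), $h$ has a zero of finite order $d\ge1$ at $f(0)$. In case (ii), $h$ is an entire function of polynomial growth, hence a polynomial of degree $d\ge1$. In both cases $q$ is the $d$--th power of a quasiconformal map, near the origin or near infinity respectively.

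We can therefore use the variables \eqref{coord} as coordinates. We obtain a continuous $W^{1,2}_{\rm loc}$ map $x(\rho,\vfi)$, which is $2\pi d$--periodic in $\vfi$ and solves \eqref{sys} by Lemma \ref{hodo}. Each curve $x(\rho,\cdot)$ winds once counterclockwise around the origin. In case (i) the map is defined for $\rho<\rho_0$, and $x\to0$ as $\rho\to-\infty$. In case (ii) it is defined for $\rho>\rho_0$, with $|x|\le Ce^{C\rho}$ and $|x|\to\infty$ as $\rho\to+\infty$.

Equation \eqref{sys} reads $x_\rho={\mathcal D}x$, where ${\mathcal D}=-N^{-1}J\partial_\vfi$. Consider the $L^2$ space of $2\pi d$--periodic maps, with scalar product $\int NX\cdot Y\,d\vfi$. The operator ${\mathcal D}$, with domain $H^1$, is self--adjoint in this space, because $-J\partial_\vfi$ is self--adjoint in the unweighted one. Its resolvent is compact. Hence there is an orthonormal basis of eigenfunctions $X_j$, with real eigenvalues $\sigma_j$ such that $|\sigma_j|\to\infty$. Taking scalar products with the $X_j$, we find
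$$
x(\rho,\cdot)=\sum_jc_j\,e^{\sigma_j\rho}X_j\qquad\hbox{in }L^2\,.
$$
In case (i), all the $\sigma_j$ with $c_j\ne0$ are positive, and we let $\sigma$ be the smallest. In case (ii), they are bounded above and not all of them are nonpositive, and we let $\sigma$ be the largest. In both cases $\sigma>0$, and $X=\sum_{\sigma_j=\sigma}c_jX_j$ is a nontrivial periodic solution of \eqref{can}.

By dominated convergence, the $L^2$ norm in $\vfi$ of $x-e^{\sigma\rho}X$ is $o(e^{\sigma\rho})$, as $\rho\to-\infty$ in case (i) and as $\rho\to+\infty$ in case (ii). This difference solves \eqref{sys}, so by \eqref{qr} it is $o(e^{\sigma\rho})$ uniformly in $\vfi$. Since $X$ never vanishes, it winds once counterclockwise around the origin, and $|x|\asymp e^{\sigma\rho}\asymp|D^2u|^\sigma$. Theorem \ref{homS} (i) now gives $a=1/\sigma\ge\aom$.
\end{proof}

\subsection{Optimal regularity}

We first show that the Hessian is Lipschitz away from its zeros.

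\begin{lemma}\label{lip}
Let $F$ be homogeneous and let $u$ solve \eqref{eq} in $B_1$. If
$$
\eps:=\sup_{B_1}|q-q(0)|\le\frac12\,|q(0)|\,,
$$
then $D^2u$ is Lipschitz in $B_{1/4}$, with constant at most $C(\omega)\,\eps$.
\end{lemma}

\begin{proof}
We may assume $\eps>0$ and $|q(0)|=1$.

Suppose first that $\tau$ is smooth, and allow $\eps\le3/4$. Then $u$ is smooth by Schauder theory. The map $\xi=(\rho,\vfi)$ defined by \eqref{coord} is single valued, smooth and quasiregular in $B_1$, and $|\xi-\xi(0)|\le C\eps$. Outside a discrete set, $\xi$ has local inverses $x(\rho,\vfi)$. They solve the elliptic system \eqref{sys}, and so they are smooth.

The coefficients of \eqref{sys} do not depend on $\rho$. Hence $x_\rho$ is again a solution, and it is quasiregular. Moreover $|x_\rho|\asymp|Dx|\asymp|D\xi|^{-1}$, with constants depending only on $\omega$. Thus the complex valued function $g=1/(x_\rho\circ\xi)$ is well defined and quasiregular outside the discrete set, and $|g|\asymp|D\xi|$. Being locally bounded, $g$ extends to a quasiregular map of $B_1$, with a constant depending only on $\omega$. Applying \eqref{qr} to $g$ and to $\xi-\xi(0)$ in smaller discs, we obtain
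$$
\sup_{B_{1/2}}|D\xi|\le C\,\|D\xi\|_{L^2(B_{3/4})}\le C\eps\,.
$$
Since $D^2u=e^\rho\Gamma(\vfi)$, this gives $|D^3u|\le C\eps$ in $B_{1/2}$.

In general, let $\tau_j$ be mollifications of $\tau$. They satisfy \eqref{tau} by convexity, so the operators $F_j=(\Lambda+\lambda)(t-|q|\tau_j(\vfi))$ satisfy \eqref{ell}. Let $u_j$ solve $F_j(D^2u_j)=0$ in $B_{3/4}$, with $u_j=u$ on the boundary. As $F_j(D^2u)\to0$ uniformly, the comparison principle gives $u_j\to u$ uniformly. By \eqref{nir} the convergence holds in $C^2(\overline{B}_{1/2})$. We apply the smooth case to $u_j$ in $B_{1/2}$ and let $j\to\infty$.
\end{proof}

For nonhomogeneous operators we assume the following, for some constant $V$:
\begin{equation}\label{V}
\begin{gathered}
\hbox{for all }M,M'\in{\mathcal S}_2\hbox{ with }|M'|\le1,\hbox{ the function}\\
s\mapsto\frac{F(M+sM')-F(M)}{s}\hbox{ has total variation at most }V\hbox{ on }(0,+\infty)\,.
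\end{gathered}
\end{equation}
This condition is preserved, with the same $V$, by pointwise limits and by the rescalings $F\mapsto F(M_0+\eps\,\cdot)/\eps$.

\begin{lemma}\label{decay}
Let $0<\alpha<\aom$, and let $F$ be homogeneous or satisfy \eqref{V}. If $u$ solves \eqref{eq} in $B_1$ and $E_u(r)=\sup_{B_r}|q-q(0)|$, then
$$
E_u(r)\le C\,r^\alpha E_u(1)\qquad\hbox{for }0<r<1\,.
$$
The constant $C$ depends only on $\omega$ and $\alpha$ in the first case, and also on $V/\lambda$ in the second.
\end{lemma}

\begin{proof}
We normalize $\lambda=1$ and argue by contradiction. Then there are operators $F_j$ in one of the two classes, solutions $u_j$ and radii $\bar r_j$ with $E_{u_j}(\bar r_j)>j\,\bar r_j^{\,\alpha}E_{u_j}(1)$. Let $r_j$ maximize $r^{-\alpha}E_{u_j}(r)$ on $[\bar r_j,1]$, and put $\eps_j=E_{u_j}(r_j)$. Then $r_j\to0$ and
\begin{equation}\label{growth}
E_{u_j}(Rr_j)\le R^\alpha\eps_j\qquad\hbox{for }1\le R\le1/r_j\,.
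\end{equation}
Let $p_j$ be the second order Taylor polynomial of $u_j$ at the origin, and $M_j=D^2u_j(0)$. The functions
$$
v_j(x)=\frac{(u_j-p_j)(r_jx)}{r_j^2\,\eps_j}
$$
solve $G_j(D^2v_j)=0$, where $G_j=F_j(M_j+\eps_j\,\cdot)/\eps_j$ satisfies \eqref{ell} and $G_j(0)=0$. By \eqref{growth} and \eqref{nir}, along a subsequence $G_j\to G$ locally uniformly and $v_j\to v$ in $C^2_{\rm loc}(\R^2)$. The limit vanishes at the origin with its first and second derivatives, and
\begin{equation}\label{limit}
G(D^2v)=0\ \hbox{ in }\R^2\,,\qquad E_v(1)=1\,,\qquad E_v(R)\le R^\alpha\ \hbox{ for }R\ge1\,.
\end{equation}

\emph{Homogeneous operators.} Suppose that $M_j/\eps_j\to M_0$ along a subsequence. We may also assume that $F_j$ converges to a homogeneous operator $F$. Then $v+\frac12M_0x\cdot x$ solves \eqref{eq} in $\R^2$, and \eqref{limit} contradicts Theorem \ref{liou}.

Otherwise $|M_j|/\eps_j\to\infty$. For fixed $R\ge4$ and large $j$, by \eqref{growth} we can apply Lemma \ref{lip} to $u_j$ in $B_{Rr_j}$. It gives $\eps_j\le C(\omega)R^{\alpha-1}\eps_j$, which is false for large $R$.

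\emph{Operators satisfying \eqref{V}.} The limit $G$ satisfies \eqref{V} too. Hence $G(s\,\cdot)/s$ converges as $s\to+\infty$, locally uniformly, to a homogeneous operator $\bar G$ satisfying \eqref{ell}. The function $E_v$ is unbounded, for otherwise \eqref{nir} in large discs would show that $D^2v$ is constant.

Fix $\alpha'\in(\alpha,\aom)$, and let $R_j$ maximize $R^{-\alpha'}E_v(R)$ on $[j,+\infty)$. Then $E_v(R_j)\to\infty$. As before, a subsequence of $v(R_jx)/(R_j^2E_v(R_j))$ converges in $C^2_{\rm loc}(\R^2)$ to a solution $w$ of $\bar G(D^2w)=0$, with $E_w(1)=1$ and $E_w(R)\le R^{\alpha'}$ for $R\ge1$. This again contradicts Theorem \ref{liou}.
\end{proof}

\begin{theorem}\label{main}
Let $F$ be homogeneous and satisfy \eqref{ell}, and let $u$ be a bounded viscosity solution of \eqref{eq} in $B_1\subset\R^2$. Then
$$
u\in C^{2,\aom}_{\rm loc}(B_1)\,,
$$
with $\aom$ given by \eqref{alpha}, and $u$ is locally $C^{2,1}$ outside a discrete subset of $B_1$. Moreover, for $0<\alpha<\aom$,
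\begin{equation}\label{est}
\|u\|_{C^{2,\alpha}(B_{1/2})}\le C\,\|u\|_{L^\infty(B_1)}\,,
\end{equation}
where $C$ depends only on $\omega$ and $\alpha$.

For every $\omega>1$, the Isaacs operator \eqref{median} has a solution which does not belong to $C^{2,\alpha}(B_{1/2})$ for any $\alpha>\aom$.
\end{theorem}

\begin{proof}
By \eqref{nir}, $|D^2u|\le C\|u\|_{L^\infty(B_1)}$ in $B_{3/4}$. Lemma \ref{decay}, applied in the discs $B_{1/4}(x_0)$ with $x_0\in B_{1/2}$, then gives \eqref{est}.

For the first statement we may assume that $D^2u$ is not constant. By Theorem \ref{liou} (i) its zeros are isolated, and by Lemma \ref{lip} it is locally Lipschitz outside them. Consider a zero, say the origin, so that $|D^2u(x)|\asymp|x|^a$ with $a\ge\aom$. For small $x\ne0$, we subtract an affine function from $u$ and apply \eqref{nir} in $B_{|x|/2}(x)$. This gives
$$
|q(y)-q(x)|\le C\,|q(x)|\left(\frac{|y-x|}{|x|}\right)^{\alpha_0}\qquad\hbox{for }|y-x|\le\frac{|x|}4\,.
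$$
Hence Lemma \ref{lip} applies in $B_{\delta|x|}(x)$, with $\delta>0$ independent of $x$. It yields $|D^3u(x)|\le C|x|^{a-1}$ a.e.\ near the origin. Together with $|D^2u(x)|\le C|x|^a$, this shows that $D^2u$ is H\"older continuous near the origin, with exponent $\min\{a,1\}\ge\aom$.

Finally, the solution $U$ in Theorem \ref{homS} (ii) has a nonzero Hessian which is homogeneous of degree $\aom$.
\end{proof}

\begin{theorem}\label{tame}
Let $F$ satisfy \eqref{ell}, \eqref{V} and $F(0)=0$. Then, for $0<\alpha<\aom$, bounded viscosity solutions of \eqref{eq} in $B_1\subset\R^2$ satisfy \eqref{est}, with $C$ depending only on $\omega$, $\alpha$ and $V/\lambda$. In this class of operators, $\aom$ cannot be replaced by a larger number.
\end{theorem}

\begin{proof}
The estimate follows from \eqref{nir} and Lemma \ref{decay} as above. The operator $F_*$ satisfies \eqref{V} by the next remark, and this gives the optimality.
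\end{proof}

\begin{remark}\label{ex}
{\rm The difference quotients in \eqref{V} are bounded by $2\Lambda$. Thus the condition holds in each of the following cases.
\begin{itemize}
\item $F$ is obtained from $m$ affine functions by taking maxima and minima. On each line $F$ then has at most $m^2$ affine pieces, and the quotient is monotone on each of them. One can take $V=4\Lambda m^2$.
\item $F$ is the difference of two convex Lipschitz functions, since the quotients of these are bounded and monotone.
\item $F$ is semialgebraic, since the number of intervals of monotonicity is bounded in a semialgebraic family of functions, see \cite[Chapter 3]{vdD}.
\end{itemize}}
\end{remark}

\begin{corollary}
Let $0<\alpha<\aom$, and let $a,b$ range over finite sets. Assume that $A_{ab}$ and $f_{ab}$ belong to $C^{0,\alpha}(B_1)$, with $\lambda I\le A_{ab}(x)\le\Lambda I$. Then every viscosity solution of
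$$
\min_a\max_b\,\big\{\tr\big(A_{ab}(x)D^2u\big)+f_{ab}(x)\big\}=0\qquad\hbox{in }B_1\subset\R^2
$$
belongs to $C^{2,\alpha}_{\rm loc}(B_1)$.
\end{corollary}

\begin{proof}
Write the equation as $F(D^2u,x)=0$. Caffarelli's perturbation theorem \cite[Theorem 8.1]{CC} gives $C^{2,\alpha}$ estimates under two hypotheses. The first is
$$
|F(M,x)-F(M,x_0)|\le C(1+|M|)\,|x-x_0|^\alpha\,,
$$
which clearly holds. The second is that the frozen equations $F(M+D^2w,x_0)=0$, where $F(M,x_0)=0$, have uniform interior $C^{2,\bar\alpha}$ estimates for some $\bar\alpha>\alpha$. This holds for any $\bar\alpha\in(\alpha,\aom)$, by Theorem \ref{tame} and Remark \ref{ex}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS} S.N. Armstrong, B. Sirakov, C.K. Smart, \emph{Singular solutions of fully nonlinear elliptic equations and applications}, Arch. Ration. Mech. Anal. 205 (2012), 345--394.

\bibitem{ACFJK} K. Astala, A. Clop, D. Faraco, J. J\"a\"askel\"ainen, A. Koski, \emph{Improved H\"older regularity for strongly elliptic PDEs}, arXiv:1906.10906.

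\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}, Princeton University Press, 2009.

\bibitem{BK} A. Baernstein II, L.V. Kovalev, \emph{On H\"older regularity for elliptic equations of non-divergence type in the plane}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 4 (2005), 295--317.

\bibitem{CC} L.A. Caffarelli, X. Cabr\'e, \emph{Fully Nonlinear Elliptic Equations}, Amer. Math. Soc. Colloq. Publ. 43, 1995.

\bibitem{vdD} L. van den Dries, \emph{Tame Topology and O-minimal Structures}, Cambridge University Press, 1998.

\bibitem{FR} X. Fern\'andez-Real, X. Ros-Oton, \emph{Regularity Theory for Elliptic PDE}, EMS Press, 2022.

\bibitem{G} A. Goffi, \emph{On the smoothness of solutions of fully nonlinear second order equations in the plane}, arXiv:2512.00951.

\bibitem{HZ} Z. Hou, J.-F. Zhu, \emph{Improved H\"older regularity for elliptic equations of non-divergence type in the plane}, arXiv:2604.11536.

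\bibitem{HuZ} J. Huang, J.-F. Zhu, \emph{Sharp H\"older regularity for autonomous Beltrami equations}, arXiv:2610.25702.

\bibitem{IM} T. Iwaniec, J.J. Manfredi, \emph{Regularity of $p$-harmonic functions on the plane}, Rev. Mat. Iberoamericana 5 (1989), 1--19.

\bibitem{L} F. Leoni, \emph{Homogeneous solutions of extremal Pucci's equations in planar cones}, arXiv:1608.02152.

\bibitem{M} C.B. Morrey, \emph{On the solutions of quasi-linear elliptic partial differential equations}, Trans. Amer. Math. Soc. 43 (1938), 126--166.

\bibitem{NTV} N. Nadirashvili, V. Tkachev, S. Vl\u{a}du\c{t}, \emph{A non-classical solution to a Hessian equation from Cartan isoparametric cubic}, Adv. Math. 231 (2012), 1589--1597.

\bibitem{N} L. Nirenberg, \emph{On nonlinear elliptic partial differential equations and H\"older continuity}, Comm. Pure Appl. Math. 6 (1953), 103--156.

\bibitem{S} L. Simon, \emph{Schauder estimates by scaling}, Calc. Var. Partial Differential Equations 5 (1997), 391--407.

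\bibitem{T} G. Talenti, \emph{Equazioni lineari ellittiche in due variabili}, Matematiche (Catania) 21 (1966), 339--376.

\end{thebibliography}

\end{document}
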